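\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}
\newcommand{\Rset}{\mathbb R}\newcommand{\Cset}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}
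\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Residual Entropy and Asymptotic Completeness]
{Residual Entropy of Quantum Impurities\\ and Asymptotic Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quantum impurity, M\o ller morphism, asymptotic completeness, Jones index, relative entropy, third law of thermodynamics, Kondo effect}

\begin{abstract}
A finite quantum system coupled to a Fermi sea can keep a fractional amount of entropy at zero temperature. We show that this residual entropy measures the failure of asymptotic completeness. For every local coupling to chiral free fermions, of arbitrary strength, the M\o ller morphisms define subfactors of finite Jones index at zero temperature, and the residual entropy is half the logarithm of this index. Hence the third law of thermodynamics holds if and only if the scattering is asymptotically complete, and the ground state degeneracy $g$ of Affleck and Ludwig is either of the form $2\cos(\pi/n)$ or at least $2$. For the spin-$\frac12$ Kondo model with any number of channels we prove that $g<2$ at every sufficiently weak antiferromagnetic coupling. This yields the Kondo effect in the sense that the impurity has no spontaneous magnetization.
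\end{abstract}
\maketitle

\section{Introduction}

This paper relates the scattering theory of a small quantum system in a stream of fermions to its thermodynamics at low temperature, and applies the relation to the Kondo model. We begin with the background and then describe the results.

In the scattering theory of K\"ummerer and Maassen \cite{KM00} a system $\CA$ interacts with an environment which is moved past it by a shift. The coupling is \emph{asymptotically complete} if all observables eventually become observables of the environment. Gohm, Haag and K\"ummerer \cite{GHK17} showed for tight transitions on $\CB(\CH)$ that this is equivalent to universal preparability of all normal states. An asymptotically complete system can thus be made to forget its initial state. One may then ask how much an incomplete system retains, and whether this amount can be measured. We answer both questions at zero temperature for Hamiltonian couplings, without a Markov approximation. Here M\o ller morphisms go back to Robinson \cite{Ro73}. Their invertibility is known for weak interactions \cite{BM83}, but it cannot be expected in general.

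The guiding example is the Kondo model \cite{Ko64}, in which a spin $\frac12$ is coupled antiferromagnetically to $k$ channels of conduction electrons. Its perturbation series develops logarithmic divergences as the temperature $T$ goes to zero. The numerical renormalization group \cite{Wi75}, the Bethe ansatz \cite{AD84,TW84} and conformal field theory \cite{AL91} predict that the free spin disappears, however weak the coupling. The free energy of the impurity should behave like
\[
E_0-T\log g+o(T),\qquad g=2\cos\frac{\pi}{k+2}.
\]
The number $\log g$ is the \emph{residual entropy}. For $k\ge2$ one also expects outgoing states outside the Fock space of the electrons \cite{ML97}. The only proof of the Kondo effect known to us which does not rest on the Bethe ansatz concerns a hierarchical model \cite{BGJ15}. For a general impurity the residual entropy is a difference of two infinite entropies, and even a lower bound for it is a problem, see \cite{FK04}.

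Our main result, Theorem \ref{th:main}, applies to every local coupling of a finite system to chiral free fermions. It states that the above expansion holds and that \emph{$g^2$ is the Jones index of the range of the M\o ller morphism}. So the residual entropy exists, it is never negative, and it vanishes exactly for asymptotically complete couplings. By the theorem of Jones \cite{Jo83} the numbers $2\cos(\pi/n)$ are the only possible values of $g$ below $2$. We assume neither integrability nor the existence of a conformal fixed point.

Several earlier ideas enter the proof. The closest is Longo's identification of the logarithm of a statistical dimension with an increment of free energy \cite{Lo97}. There a covariant superselection sector is given, while here the sector has to be produced from a microscopic Hamiltonian. Monotonicity of relative entropy was applied to boundary entropy in \cite{CST16}. Our Lemma \ref{lem:work} and Proposition \ref{prop:sum} are relatives of Wall's variational formula and of the sum rule studied in \cite{CF20}, and the notion of work is that of \cite{PW78}.

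The paper is organized as follows.

In Section \ref{sec:model} we define the model and the index, and state the results from the literature which we need.

In Section \ref{sec:work} we express the free energy by relative entropies of half-lines. Their growth is bounded from below by the work which can be extracted from a state. This gives a monotone functional, see Corollary \ref{cor:mono}.

In Section \ref{sec:ground} we attach subfactors to every ground state. The sum rule in Proposition \ref{prop:sum} shows that their index is finite and expresses it by the entropies of two overlapping half-lines.

Section \ref{sec:main} combines these results into Theorem \ref{th:main}. It also shows that asymptotic completeness is stable and that a value $g<2$ cannot be increased by a small perturbation.

In Section \ref{sec:kondo} we prove $g<2$ for weakly coupled antiferromagnetic Kondo models and deduce the absence of spontaneous magnetization (Theorem \ref{th:kondo}). We do not prove the predicted value $n=k+2$.

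Inner products are linear in the second argument. We refer to \cite{BR97} for KMS states and ground states, and to \cite{Ta03} for modular theory and spatial derivatives. If a self-adjoint unitary $\Gamma$ grades a von Neumann algebra $\CM$, we write $\CM^t$ for its conjugate by $(1+i\Gamma)/(1+i)$. Then $\CM^\sharp:=(\CM^t)'$ is the graded commutant.

\section{Local Couplings and M\o ller Morphisms}\label{sec:model}

Let $\CC$ be the CAR algebra over $L^2(\Rset;\Cset^N)$, with annihilation operators $c(f)$, and let $\CC(I)$ be the $C^*$-subalgebra belonging to an interval $I$. The impurity is $\CA=M_d$, graded by a self-adjoint unitary. The grading is trivial for a spin and non-trivial for fermionic levels. We form the graded tensor products $\CB=\CA\hat\otimes\CC$ and $\CB(I)=\CA\hat\otimes\CC(I)$.

Diffeomorphisms between intervals act unitarily on half-densities. They induce isomorphisms of the algebras $\CB(I)$ which fix $\CA$. The free dynamics $\alpha_t$ is the translation by $t$ to the right. We denote its generator by $\delta$, and the generator of the dilations $x\mapsto e^sx$ by $\partial$. An element is \emph{smooth} if it lies in $\CB(I)$ for a bounded $I$ and is norm smooth under the affine group. The smooth elements form a core for $\delta$.

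On $\CC$ the free dynamics has a unique $\beta$-KMS state $\psi_\beta$ and a unique ground state $\psi$, the Fermi sea \cite[Section 5.3]{BR97}. Put
\[
\chi_\beta=\Tr\otimes\psi_\beta,\qquad\chi=\Tr\otimes\psi,\qquad I_r^+=(-r,\infty),\qquad I_r^-=(-\infty,r).
\]
The following facts about the GNS representation of $\chi$ are standard, see \cite[Sections 13--15]{Wa98} and \cite{BJL02}.

\begin{itemize}
\item[(F1)] $\chi$ is invariant under the affine group. The algebra $\CB(I_r^\pm)''$ is a type III factor, and the GNS vector is cyclic and separating for it. The modular group is the dilation by $e^{\mp2\pi s}$ about the end point, with generator $-2\pi(r\delta\pm\partial)$.
\item[(F2)] Twisted duality: $\CB(a,\infty)''\cap(\CB(b,\infty)'')^\sharp=\CC(a,b)''$ for $a<b$, and likewise for left half-lines.
\end{itemize}

\begin{Definition}
A \emph{local coupling} is an even self-adjoint polynomial $V$ in the elements of $\CA$ and in operators $c(f),c(f)^*$ with $f\in C_c^\infty((-1,1);\Cset^N)$. The interacting dynamics $\tau$ has the generator $\delta_V=\delta+i[V,\cdot\,]$.
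\end{Definition}

This includes the Kondo and Anderson models with linear dispersion and compactly supported form factors. We have $\tau_t=\Ad U_t\circ\alpha_t$. The Dyson series shows that for $t\ge0$ the unitary $U_t$ is a smooth element of $\CB(-1,t+1)$, and that
\begin{equation}\label{eq:cocycle}
iU_t\,\delta(U_t^*)=\tau_t(V)-V .
\end{equation}
It follows that
\begin{equation}\label{eq:half}
\tau_{\pm t}\big(\CB(I^\pm_{r+t})\big)=\CB(I_r^\pm)\qquad(r\ge1,\ t\ge0).
\end{equation}

The \emph{M\o ller morphisms} $\gamma_\pm=\lim_{t\to\pm\infty}\tau_t\alpha_{-t}:\CC\to\CB$ exist, because on local elements the expression is eventually constant. They satisfy $\tau_t\gamma_\pm=\gamma_\pm\alpha_t$. Moreover, $\gamma_\pm$ maps $\CC(I_1^\pm)$ into $\CB(I_1^\pm)$ and is the identity on the complementary half-line. The algebra $\CB(I_1^+)$ consists of the impurity and the part of the field which has not yet left it. It is the analogue of the algebra of the one-sided chains in \cite{GHK17}.

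\begin{Definition}\label{def:ac}
Let $\omega$ be an even ground state of $\tau$, with GNS representation $\pi$. Put $\CM_\pm=\pi(\CB(I_1^\pm))''$ and $\CN_\pm=\pi(\gamma_\pm\CC(I_1^\pm))''$, and let $p_\pm$ be the support of $\omega$ in $\CM_\pm$. We write $\Ind_\pm(\omega)$ for the minimal index of
\[
\CN_\pm p_\pm\subset p_\pm\CM_\pm p_\pm .
\]
We call $V$ \emph{asymptotically complete in $\omega$} if both inclusions are equalities.
\end{Definition}

Proposition \ref{prop:exp} will show that these are inclusions of factors. The support projections discard excited bound states. If $p_\pm=1$, then completeness says that the scattering states $\pi(\gamma_\pm\CC)\Omega$ are dense.

We need the following facts on the index \cite{Ko86,Hi88,Lo89}. For a faithful normal conditional expectation $Q:\CM\to\CN$ between factors there is a dual operator valued weight $Q^{-1}$ from $\CN'$ to $\CM'$. It is characterized by the identity of spatial derivatives
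\begin{equation}\label{eq:dual}
\frac{d(\varphi'\circ Q^{-1})}{d\varphi}=\frac{d\varphi'}{d(\varphi\circ Q)}
\end{equation}
for faithful normal states $\varphi$ on $\CN$ and $\varphi'$ on $\CM'$. The index $Q^{-1}(1)$ lies in $\{4\cos^2(\pi/n):n\ge3\}\cup[4,\infty]$, and it is $1$ only if $\CN=\CM$. Its minimum over $Q$ is the minimal index. If $\CN'\cap\CM=\Cset$ then $Q$ is unique. The square root of the minimal index is additive over finite partitions of unity in $\CN'\cap\CM$.

Finally let $S(\varphi|\chi)$ be the relative entropy of a state $\varphi$, which for matrices is $\varphi(\log\varphi-\log\chi)$. We write $S_r^\pm(\varphi)$ for the relative entropy of the restrictions to $\CB(I_r^\pm)$. The following properties are in \cite[Chapters 5 and 12]{OP93}, except for (S4), which is \cite{JP03} combined with (F1).

\begin{itemize}
\item[(S1)] $S_r^\pm$ is weak$^*$ lower semicontinuous, increasing in $r$, and at least $-\log d$.
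\item[(S2)] If $\varphi=\sum p_i\varphi_i$ then $\sum p_iS(\varphi_i|\chi)=S(\varphi|\chi)+\sum p_iS(\varphi_i|\varphi)$.
\item[(S3)] For a KMS functional $\chi$ and self-adjoint $h$, Araki's perturbed functional $\chi^h$ satisfies $\log\chi^h(1)=\max_\varphi(\varphi(h)-S(\varphi|\chi))$. The maximum is attained at the normalization of $\chi^h$.
\item[(S4)] For a smooth unitary $u\in\CB(I_r^\pm)$,
\[
S_r^\pm\big(\varphi(u^*\cdot u)\big)=S_r^\pm(\varphi)-2\pi i\,\varphi\big(u^*(r\delta\pm\partial)(u)\big).
\]
\item[(S5)] If $\varphi$ is given by a cyclic vector $\Omega$ for $\CM$, and $\varphi'$ is the state of $\Omega$ on $\CM'$, then $S(\varphi|\chi)=-\la\Omega,\log(d\chi/d\varphi')\Omega\ra$. The negative part of this spectral integral is finite.
\end{itemize}

As a bounded perturbation of $\alpha$, the dynamics $\tau$ has a unique $\beta$-KMS state $\omega_\beta=\chi_\beta^{-\beta V}/Z(\beta)$. The number
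\[
Z(\beta)=\chi_\beta^{-\beta V}(1)
\]
is the \emph{impurity partition function}. Formally it is the partition function of the coupled system divided by that of the free field. The free energy of the impurity is $-\beta^{-1}\log Z(\beta)$.

\section{Extractable Work and Half-Line Entropies}\label{sec:work}

Ground states of $\tau$ need not lie in the Fock representation. We therefore measure the energy of a state by the work which can be extracted from it with the help of an ancilla.

\begin{Definition}
For a state $\varphi$ on $\CB$ and a smooth unitary $u\in M_n(\CB)$ with first column $(v_j)$ put
\[
\varphi^u=\sum_j\varphi(v_j^*\cdot v_j),\qquad w(\varphi,u)=i\sum_j\varphi\big(v_j^*\delta(v_j)\big).
\]
Let $\CE_I(\varphi)\in[0,\infty]$ be the supremum of $w(\varphi,u)$ over all $n$ and all smooth unitaries in $M_n(\CB(I))$. Put $e_I(\varphi)=\CE_I(\varphi)+\varphi(V)$.
\end{Definition}

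The functional $e_I$ is convex, lower semicontinuous and increasing in $I$. If $u$ and $u'$ use separate ancillas then $w(\varphi,u'u)=w(\varphi,u)+w(\varphi^u,u')$. Hence for smooth unitaries $u\in M_n(\CB(I))$
\begin{equation}\label{eq:comp}
\CE_I(\varphi)\ge w(\varphi,u)+\CE_I(\varphi^u).
\end{equation}
For $n=1$ equality holds, as we see by applying the inequality to $u^*$.

\begin{Lemma}\label{lem:work}
For $R>r$ we have $S_R^\pm(\varphi)\ge S_r^\pm(\varphi)+2\pi(R-r)\,\CE_{I_r^\pm}(\varphi)$.
\end{Lemma}

\begin{proof}
We may assume that $S_R^\pm(\varphi)<\infty$. Tensoring $\varphi$ with the first vector state of $M_n$, and $\chi$ with the trace, changes neither entropy. Now apply a smooth unitary $u\in M_n(\CB(I_r^\pm))$. By (S4) the difference of the two entropies becomes $S_R^\pm(\varphi)-S_r^\pm(\varphi)-2\pi(R-r)w(\varphi,u)$. By (S1) this is non-negative.
\end{proof}

The next result shows that the least possible energy can be computed on any of the half-lines.

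\begin{Proposition}\label{prop:E0}
Let $E_0=\min_\varphi e_\Rset(\varphi)$. Then $\min_\varphi e_{I_r^\pm}(\varphi)=E_0$ for all $r\ge1$. The minimum of $e_\Rset$ is attained at an even ground state of $\tau$.
\end{Proposition}

\begin{proof}
The minima exist by compactness. They are finite because $\CE_\Rset(\chi/d)=0$. Apply \eqref{eq:comp} to $u=U_t^*$, use \eqref{eq:cocycle} and translate. This gives
\[
e_{I^+_{r+t}}(\varphi\circ\tau_t)=e_{I_r^+}(\varphi)\qquad(r\ge1,\ t\ge0).
\]
So the minimum of $e_{I_r^+}$ does not depend on $r$. The sets of minimizers are then compact and decreasing in $r$, and they have a common point. Since $e_\Rset=\sup_re_{I_r^+}$, the common minimum is $E_0$. The argument for left half-lines is symmetric.

By convexity $e_\Rset$ has an even minimizer $\omega$. From $e_\Rset(\omega^u)\ge e_\Rset(\omega)$ and \eqref{eq:comp} we get $-i\sum_j\omega(v_j^*\delta_V(v_j))\ge0$. For $u=e^{i\eps a}$ with smooth self-adjoint $a$, the first order in $\eps$ gives $\omega\circ\delta_V=0$. For $u=\exp\eps\left(\begin{smallmatrix}0&-x^*\\x&0\end{smallmatrix}\right)$ with smooth $x$, the second order then gives $-i\omega(x^*\delta_V(x))\ge0$. Thus $\omega$ is a ground state.
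\end{proof}

Together these two results give the monotone functional.

\begin{Corollary}\label{cor:mono}
For every state $\varphi$ the quantities
\[
F_r^\pm(\varphi):=S_r^\pm(\varphi)+2\pi r\big(\varphi(V)-E_0\big)
\]
are non-decreasing in $r\ge1$.
\end{Corollary}

The parameter $2\pi r$ plays the role of an inverse temperature.

\begin{Proposition}\label{prop:thermal}
There is a self-adjoint $W\in\CB(-1,1)$ such that, for $\beta=2\pi R\to\infty$ and for both signs,
\[
-\log Z(\beta)-\beta E_0=\min_\varphi\big(F_R^\pm(\varphi)\pm\varphi(W)\big)+O(1/R).
\]
Up to $O(1/R)$ the minimum is attained at states $\varphi_\beta^\pm$ with $\varphi_\beta^\pm-\omega_\beta\to0$ in the weak$^*$ topology.
\end{Proposition}

\begin{proof}
The diffeomorphism $x\mapsto\pm R(e^{\pm x/R}-1)$ induces an isomorphism $j_\pm:\CB\to\CB(I_R^\pm)$. By (F1) it carries $\alpha_t$ to the modular automorphism of $\chi$ at time $-t/\beta$. Uniqueness of the KMS state gives $\chi\circ j_\pm=\chi_\beta$. By (S3),
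\[
-\log Z(\beta)=\min_\varphi\big(S_R^\pm(\varphi)+2\pi R\,\varphi(j_\pm V)\big),
\]
and every state $\varphi_\beta^\pm$ extending $\omega_\beta\circ j_\pm^{-1}$ is a minimizer.

The two diffeomorphisms are the members $\eps=\pm1/R$ of the smooth family $(e^{\eps x}-1)/\eps$, which is the identity at $\eps=0$. Since $\|c(f)\|=\|f\|$, Taylor expansion of the test functions gives $2\pi R\,j_\pm V=2\pi RV\pm W+O(1/R)$ in norm. It also gives $j_\pm^{-1}(x)\to x$ for polynomials $x$ with test functions in $C_c^\infty$, which proves the last claim.
\end{proof}

\section{Ground States and Subfactors}\label{sec:ground}

Let $\omega$ be an even ground state of $\tau$ with GNS triple $(\pi,\CH,\Omega)$. Let $H\ge0$ be the Hamiltonian and $\Gamma$ the grading operator, so that $H\Omega=0$ and $\Gamma\Omega=\Omega$. We omit $\pi$, and we write $\omega$ for the vector state of $\Omega$ on any algebra. The operator $H-V$ implements $\alpha$.

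\begin{Lemma}\label{lem:normal}
On $\CC(-\infty,-1)$ and on $\CC(1,\infty)$ we have $\omega=\psi$. For every half-line $I$ the restriction of $\pi$ to $\CB(I)$ is quasi-equivalent to the representation defined by $\chi$.
\end{Lemma}

\begin{proof}
The states $\omega\circ\gamma_\pm$ are ground states of $\alpha$, so they equal $\psi$. This gives the first claim.

A homogeneous $x\in\CB(-\infty,1)$ graded commutes with $\CC(1,\infty)$. Hence the functional of $x\Omega$ on $\CC(1,\infty)$ is dominated by $\|x\|^2\psi$. The vectors $yx\Omega$ with $y\in\CC(1,\infty)$ are total, so $\pi$ is $\psi$-normal on $\CC(1,\infty)$. Because $\alpha$ is implemented, the same holds on every right half-line. Adjoining the finite dimensional algebra $\CA$ preserves normality, and a normal representation of a factor is faithful. Left half-lines are treated in the same way.
\end{proof}

So (F2) can be used on $\CH$. Put $\CM=\CM_+$, $p=p_+$ and $\CL=\CC(-\infty,-1)''$. We now identify the failure of completeness with the failure of duality between $\CL$ and $\CM$.

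\begin{Proposition}\label{prop:exp}
The vector $\Omega$ is cyclic for $\CM$, and there is an $\omega$-preserving normal conditional expectation from $\CM^\sharp$ onto $\CL$. The projection $p$ commutes with $\CN_+$, and $\CN_+p\subset p\CM p$ is anti-isomorphic to $\CL\subset\CM^\sharp$. The mirror statements hold for $\CM_-$.
\end{Proposition}

\begin{proof}
By \eqref{eq:half} the algebras $\CM(t)=e^{itH}\CM e^{-itH}$ decrease in $t$, and $\CM(t)=\CB(t-1,\infty)''$ for $t\le0$. Since $H\ge0$, a closed subspace which is invariant under $e^{itH}$ for all $t$ of one sign is invariant for all $t$. Applied to $\overline{\CM\Omega}$ this gives cyclicity. Applied to $p\CH=\overline{\CM'\Omega}$ it shows that the even projection $p$ lies in every $\CM(t)$.

Put $\CO(s,t)=\gamma_+(\CC(s-1,t-1))''$. Then
\[
\CO(s,t)=\CM(s)\cap\CM(t)^\sharp .
\]
For $s<t\le0$ this is (F2), and the general case follows by conjugation with the dynamics. In particular $p$ commutes with $\CO(s,t)$.

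The identity persists after reduction by $p$. Indeed, suppose $x\in\CM(t)^\sharp$ and $xp\in p\CM(s)p$. The graded commutators of $x$ with $\CM(s)^\sharp$ lie in the factor $\CM(t)^\sharp$ and are annihilated by $p$. So they vanish, and $x\in\CM(s)$.

On $p\CH$ the vector $\Omega$ is cyclic and separating for $p\CM p$. Let $\Delta,J$ be the modular data. Since $H\ge0$, $H\Omega=0$ and $\CM(t)\subset\CM$ for $t\ge0$, the theorem of Borchers \cite{Bo92} gives
\[
\Delta^{is}H\Delta^{-is}=e^{-2\pi s}H,\qquad Je^{itH}J=e^{-itH}.
\]
Thus $\Delta^{is}$ rescales both arguments of the algebras $\CO(\cdot,\cdot)p$, and it preserves $\CO(-\infty,0)p=\CL p$. Takesaki's theorem yields the conditional expectation.

The antiunitary $(1+i\Gamma)J/(1+i)$ exchanges $p\CM(t)p$ with $\CM(-t)^\sharp p$. So it maps $\CO(s,t)p$ onto $\CO(-t,-s)p$. Hence it maps $\CL p\subset\CM^\sharp p$ onto $\CN_+p\subset p\CM p$.
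\end{proof}

By \eqref{eq:half}, conjugation with the dynamics gives the same statements, with isomorphic inclusions, for all half-lines $I_r^\pm$ with $r\ge1$.

We call $\omega$ \emph{pure} if it is extremal among even states. Then $\CB$ and $\Gamma$ together act irreducibly. For a pure ground state put
\[
e(\omega)=-\inf\spec(H-V),\qquad P=H-V+e(\omega).
\]
Note that $\Omega$ is in the domain of $P$, and that $0\le\omega(P)=e(\omega)-\omega(V)\le2\|V\|$.

The incoming and the outgoing side each supply a conditional expectation. A free translation makes one of them proportional to the dual of the other, and this leads to the following sum rule.

\begin{Proposition}\label{prop:sum}
For a pure ground state the indices $\Ind_\pm(\omega)$ are finite and equal. If $g(\omega)$ denotes their square root then, for $r,r'\ge1$,
\begin{equation}\label{eq:sum}
S_r^+(\omega)+S_{r'}^-(\omega)=2\pi(r+r')\,\omega(P)-2\log g(\omega).
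\end{equation}
\end{Proposition}

\begin{proof}
In this proof let
\[
\CM=\CB(I_r^+)'',\quad\CL=\CC(-\infty,-r)'',\quad\CR=\CC(-r,\infty)'',\quad\widetilde\CM=(\CB(I_{r'}^-)'')^t .
\]
Proposition \ref{prop:exp} provides $\omega$-preserving expectations $Q:\CM'\to\CL^t$ and $\widetilde Q:\widetilde\CM'\to\CC(r',\infty)''$.

We first check that $\CL^t\subset\CM'$ is irreducible. Choose $f$ supported to the left of $-r$ and $f'$ to the right, with $\psi(c(f)^*c(f'))\ne0$. Contracting $c(f)^*c(f')$ towards $-r$ by dilations gives a central sequence $(y_n)$. By Lemma \ref{lem:normal} its weak limit points are scalars, and by (F1) they all equal $\psi(c(f)^*c(f'))$. Since $\Gamma y_n\in\CL^t\vee\CM$, this algebra contains $\Gamma$. It therefore contains $\CB$, and its commutant is trivial. The same argument applies to $\widetilde Q$. So $\Ind_+(\omega)$ and $\Ind_-(\omega)$ are the indices of $Q$ and $\widetilde Q$.

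Define self-adjoint operators by
\[
e^{-K^+}=\frac{d\chi|_{\CM}}{d\omega|_{\CM'}},\qquad e^{-K^-}=\frac{d\chi|_{\widetilde\CM}}{d\omega|_{\widetilde\CM'}} .
\]
By (S5) their expectations in $\Omega$ are $S_r^+(\omega)$ and $S^-_{r'}(\omega)$. Both commute with $\Gamma$. Since $\omega|_{\CM'}=\psi\circ Q$, the modular group of this state restricts on $\CL^t$ to that of $\psi$. By (F1), $e^{isK^+}$ therefore implements the dilation by $e^{2\pi s}$ about $-r$ on both half-lines, and hence on $\CB$. Likewise $e^{-isK^-}$ implements the dilation by $e^{2\pi s}$ about $r'$. The free translation $T=e^{-i(r+r')P}$ moves $r'$ to $-r$. By purity there is a constant $c\in\Rset$ with
\begin{equation}\label{eq:K}
-TK^-T^*=K^++c .
\end{equation}

To identify $c$, note that $T\widetilde\CM T^*=(\CA\vee\CL)^t$. So $T$ transforms $\widetilde Q$ into an expectation $Q'$ from the commutant of this algebra onto $\CR$. Equation \eqref{eq:K} says that
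\[
\frac{d(\psi\circ Q')}{d\chi|_{(\CA\vee\CL)^t}}=e^{-c}\,\frac{d\chi|_\CM}{d(\psi\circ Q)} .
\]
Let $q\in\CA$ be an even minimal projection. It lies in the centralizer of $\chi$ on both algebras, and their corners are $\CL^tq$ and $\CR q$. Restriction to $q\CH$ gives
\[
\frac{d(\psi\circ Q')}{d\psi|_{\CL^tq}}=e^{-c}\,\frac{d\psi|_{\CR q}}{d(\psi\circ Q)} .
\]
By \eqref{eq:dual} we have $Q^{-1}=e^cQ'$ and $Q'^{-1}=e^cQ$ on $q\CH$. Thus both indices equal $e^c$.

By purity again, $e^{-isK^-}Pe^{isK^-}-e^{2\pi s}P$ is a scalar. It vanishes because $\inf\spec P=0$. Now \eqref{eq:K} becomes
\[
e^{is(K^++c)}=e^{i(r+r')(e^{2\pi s}-1)P}\,e^{-isK^-}.
\]
Since $\Omega$ is in the domain of $P$, it follows that
\[
\omega\big(\sin s(K^++c)\big)+\omega\big(\sin sK^-\big)=2\pi(r+r')\,\omega(P)\,s+o(s).
\]
Integration against $\eps^{-2}e^{-s/\eps}ds$ over $s>0$ turns $\sin sx$ into $x/(1+\eps^2x^2)$. The negative parts of both spectral integrals are finite, so monotone convergence for $\eps\to0$ gives \eqref{eq:sum}.
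\end{proof}

The sum rule also limits the number of ground states. Two states are called orthogonal if their norm distance is $2$.

\begin{Proposition}\label{prop:mixed}
Every even ground state is a finite convex combination $\omega=\sum p_i\omega_i$ of mutually orthogonal pure ground states, with $p_i>0$. For every such combination and all $r\ge1$,
\begin{equation}\label{eq:mixed}
S_r^\pm(\omega)=\sum_ip_i\big(S_r^\pm(\omega_i)+\log p_i\big),\qquad\Ind_\pm(\omega)^{1/2}=\sum_ig(\omega_i).
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{eq:half} the distance of two invariant states on $\CB(I_r^\pm)$ does not depend on $r$, so it equals their distance on $\CB$. Orthogonal ground states therefore stay orthogonal on the half-lines, and (S2) gives the first formula. The GNS representation of $\omega$ is the direct sum of those of the $\omega_i$. The second formula is then the additivity of the square root of the minimal index for $\CL\subset\CM^\sharp$.

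Take $n$ orthogonal pure ground states with equal weights. By (S1), \eqref{eq:sum} and \eqref{eq:mixed} we have $-2\log d\le8\pi\|V\|-2\log n$, so $n$ is bounded. The even ground states form a closed face of the state space of the even subalgebra \cite[Theorem 5.3.37]{BR97}. Such a face is the normal state space of a corner of the bidual. We have just shown that the atomic part of this corner is finite dimensional. Its state space is compact and contains all extreme points of the face. By the Krein--Milman theorem it is the whole face, and the decomposition follows.
\end{proof}

For a pure ground state the sum rule can be written as
\begin{equation}\label{eq:Fsum}
F_r^+(\omega)+F_{r'}^-(\omega)=2\pi(r+r')\big(e(\omega)-E_0\big)-2\log g(\omega).
\end{equation}
Corollary \ref{cor:mono} shows that $e(\omega)\ge E_0$. It remains to see that equality occurs.

\begin{Lemma}\label{lem:attained}
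There is a pure ground state with $e(\omega)=E_0$.
\end{Lemma}

\begin{proof}
Let $\omega=\sum p_i\omega_i$ be the minimizer from Proposition \ref{prop:E0}. Let $P=\bigoplus P_i$ on $\CH=\bigoplus\CH_i$. It suffices to prove $\CE_\Rset(\omega)\ge\omega(P)$, for then $E_0\ge\sum p_ie(\omega_i)$.

Each summand consists of at most two irreducible representations. So $\CB''$ is a finite direct sum of type I factors. It contains $e^{itH}$ \cite[Proposition 5.3.19]{BR97}, and hence $H-V=P-\bigoplus e(\omega_i)$ is affiliated with it. The dilations constructed in Proposition \ref{prop:sum} normalize $\CB''$, rescale $P$ and fix $\bigoplus e(\omega_i)$. Thus $P$ is affiliated with $\CB''$ as well. The dilations fix the finite dimensional centre, so they are inner. For $\eps>0$ we therefore find a unitary $D\in\CB''$ with $D^*PD=\eps P$.

Put $v=D\,1_{\{0\}}(H)$. Then $Pv$ and $vP$ are bounded. For $a=\frac\pi2\left(\begin{smallmatrix}0&-v^*\\v&0\end{smallmatrix}\right)$ the unitary $e^a$ has the first column $(1-v^*v,v)$. With $\delta=i[P,\cdot\,]$ we get $w(\omega,e^a)=(1-\eps)\omega(P)$.

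By Duhamel's formula, $w(\omega,e^a)$ is strong$^*$ continuous in $(a,\delta(a))$ on bounded sets. Approximate $a$ by $\int\varrho(t)\alpha_t(a)dt$ with a mollifier $\varrho\in C_c^\infty$. Inside this integral, approximate $a$ by a bounded sequence of smooth skew-adjoint elements, using Kaplansky's theorem. This shows $\CE_\Rset(\omega)\ge(1-\eps)\omega(P)$.
\end{proof}

\section{Asymptotic Completeness and Residual Entropy}\label{sec:main}

Let $\CG$ be the set of even ground states for which $F_r^++F_r^-$ stays bounded as $r\to\infty$. We call them the \emph{ground states of least energy}. By \eqref{eq:mixed} and \eqref{eq:Fsum}, a combination $\omega=\sum p_i\omega_i$ belongs to $\CG$ if and only if $e(\omega_i)=E_0$ for all $i$. The set $\CG$ is convex by (S2) and non-empty by Lemma \ref{lem:attained}.

On $\CG$ the two non-decreasing functions $r\mapsto F_r^\pm(\omega)$ have a constant sum, so both are constant. Their average is
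\begin{equation}\label{eq:Phi}
\Phi(\omega):=\tfrac12\big(F_r^+(\omega)+F_r^-(\omega)\big)=\sum_ip_i\log\frac{p_i}{g(\omega_i)} .
\end{equation}
We can now prove the main result.

\begin{Theorem}\label{th:main}
Let $V$ be any local coupling.
\begin{itemize}
\item[(1)] As $\beta\to\infty$ the states $\omega_\beta$ converge in the weak$^*$ topology. The limit $\omega_\infty$ is the unique minimizer of $\Phi$ on $\CG$.
\item[(2)] The indices $\Ind_\pm(\omega_\infty)$ are finite and equal. Their square root $g=g(V)$ satisfies $\Phi(\omega_\infty)=-\log g$.
\item[(3)] We have
\[
\lim_{\beta\to\infty}e^{\beta E_0}Z(\beta)=g .
\]
Equivalently, the free energy of the impurity is $E_0-T\log g+o(T)$ as $T\to0$.
\end{itemize}
\end{Theorem}

\begin{proof}
Put $\theta(\beta)=-\log Z(\beta)-\beta E_0$. Use $\omega\in\CG$ as a trial state in Proposition \ref{prop:thermal} and average over the two signs. The terms with $W$ cancel, and we obtain
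\[
\limsup_{\beta\to\infty}\theta(\beta)\le\inf_\CG\Phi .
\]

Conversely, suppose $\beta_n\to\infty$ and $\omega_{\beta_n}\to\omega$. Then $\omega$ is an even ground state \cite[Proposition 5.3.23]{BR97}, and $\varphi_{\beta_n}^\pm\to\omega$. For fixed $r\ge1$, lower semicontinuity and Corollary \ref{cor:mono} give
\[
F_r^\pm(\omega)\pm\omega(W)\le\liminf_n\Big(F_{\beta_n/2\pi}^\pm(\varphi^\pm_{\beta_n})\pm\varphi^\pm_{\beta_n}(W)\Big)=\liminf_n\theta(\beta_n).
\]
So $\omega\in\CG$ and $\Phi(\omega)\le\liminf_n\theta(\beta_n)$. By compactness, $\theta(\beta)$ converges to $\min_\CG\Phi$, and every limit point of $(\omega_\beta)$ is a minimizer.

Two different elements of $\CG$ differ on some $\CB(I_r^+)$. By (S2), $\Phi$ is therefore strictly convex. This proves (1).

Write $\omega_\infty=\sum p_i\omega_i$ as in Proposition \ref{prop:mixed}. The weights can be varied without leaving $\CG$, so they minimize \eqref{eq:Phi}. Hence $p_i$ is proportional to $g(\omega_i)$ and $\Phi(\omega_\infty)=-\log\sum_ig(\omega_i)$. Together with \eqref{eq:mixed} this proves (2) and (3).
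\end{proof}

The restrictions on the index now become statements about thermodynamics.

\begin{Corollary}\label{cor:third}
For every local coupling,
\[
g\in\{2\cos(\pi/n):n\ge3\}\cup[2,\infty).
\]
If $g<2$ then $\CG=\{\omega_\infty\}$. Moreover, the following assertions are equivalent:
\begin{itemize}
\item[(a)] $V$ is asymptotically complete in $\omega_\infty$.
\item[(b)] The residual entropy $\log g$ vanishes.
\item[(c)] The residual entropy is smaller than $\frac12\log2$.
\end{itemize}
\end{Corollary}

\begin{proof}
Only the statement on $\CG$ needs an argument. If $\CG$ has two points then their midpoint is not pure, so $\CG$ contains two orthogonal pure states. For the average of these we have $\Phi\le-\log2$, and hence $g\ge2$.
\end{proof}

Affleck and Ludwig \cite{AL91} conjectured that $g$ decreases under perturbations. Here is a version for microscopic couplings.

\begin{Corollary}\label{cor:stable}
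Let $V_n\to V$ be local couplings of the same impurity which converge in norm. Then $\limsup g(V_n)\le g(V)$, and every limit point of the zero temperature states of the $V_n$ is a ground state of least energy for $V$. If $g(V)<2$ then $g(V_n)\le g(V)$ for large $n$. In particular, asymptotic completeness in $\omega_\infty$ is an open condition.
\end{Corollary}

\begin{proof}
A limit point $\omega$ is an even ground state for $V$. By its definition $E_0$ is Lipschitz continuous in $V$. Along the corresponding subsequence, (S1) gives for all $r\ge1$
\[
\tfrac12\big(F_r^+(\omega)+F_r^-(\omega)\big)\le\liminf\big(-\log g(V_n)\big)\le0 .
\]
So $\omega\in\CG$, and the first claim follows from $-\log g(V)\le\Phi(\omega)$. The remaining claims follow because the possible values below $2$ are isolated.
\end{proof}

A quadratic example shows that the constant in Corollary \ref{cor:third}(c) is sharp.

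\begin{Example}
Let $\CA$ be generated by one fermionic mode $b$, let $N=1$, and let $f$ be a real test function whose Fourier transform has no real zeros.

For $V=b^*c(f)+c(f)^*b$ the one-particle Hamiltonian is a Friedrichs model with purely absolutely continuous spectrum, and its wave operators are unitary. So $\gamma_\pm$ maps $\CC(I_1^\pm)$ onto $\CB(I_1^\pm)$ and $g=1$.

For $V=i(b+b^*)(c(f)+c(f)^*)$ the same argument applies to all Majorana generators except $i(b-b^*)$, which commutes with $V$. This element implements the grading of $\CN_+$, which is outer. Hence $\CM_+=\CN_+\rtimes\mathbb Z_2$ and $p_+=1$, so that $g=\sqrt2$. This is the effective model of Emery and Kivelson \cite{EK92} for the two-channel Kondo problem.
\end{Example}

\section{A Class of Kondo Models}\label{sec:kondo}

Let $\CA=M_2$ be trivially graded, with spin operators $s^a=\frac12\sigma^a$. Let $N=2k$, so that the field has a spin index $\mu$ and a channel index $l\le k$. For a real $f\in C_c^\infty(-1,1)$ with $\int f=1$ put
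\[
j^a(f)=\frac12\sum_{l,\mu,\nu}\sigma^a_{\mu\nu}\,c_{\mu l}(f)^*c_{\nu l}(f),\qquad b(f)=\sum_{a=1}^3s^aj^a(f).
\]
The Kondo coupling is $V=\lambda\,b(f)$. It is antiferromagnetic for $\lambda>0$. A free spin has $g=2$.

\begin{Theorem}\label{th:kondo}
As $\lambda\downarrow0$,
\begin{equation}\label{eq:kondo}
\log g\le\log2-\frac{k}{32\pi}\lambda^3+o(\lambda^3).
\end{equation}
Consequently the following holds for all sufficiently small $\lambda>0$.
\begin{itemize}
\item[(1)] We have $g=2\cos(\pi/n)$ for some integer $n\ge3$.
\item[(2)] The ground state of least energy is unique and invariant under spin rotations.
\item[(3)] The expectation of $s^3$ in the zero temperature state of $V+ts^3$ tends to $0$ as the magnetic field $t$ tends to $0$.
\end{itemize}
\end{Theorem}

\begin{Remark}
The coefficient in \eqref{eq:kondo} is the one known from formal perturbation theory for the entropy far above the Kondo temperature, cf.\ \cite{AL91,AL93}. We need no expansion at low temperature, because the following lemma bounds $g$ by quantities at a fixed scale.
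\end{Remark}

From now on we work in the GNS representation of $\chi/2$, with cyclic vector $\Omega$. Let $P_0\ge0$ be the generator of $\alpha$, and let $e^{-K^\pm}$ be the modular operator of $\CB(I_1^\pm)''$.

\begin{Lemma}\label{lem:bound}
Let $u\in\CB(-1,1)$ be a smooth unitary. Let $V_0$ differ from $u^*Vu-iu^*\delta(u)$ by a real constant. If $h^\pm\in\CB(-1,1)$ are self-adjoint and $h^++h^-=-4\pi V_0$, then
\[
2\log g\le\log\chi^{h^+}(1)+\log\chi^{h^-}(1)+4\pi\inf\spec(P_0+V_0).
\]
Here $\chi^{h^\pm}$ is formed on $\CB(I_1^\pm)$.
\end{Lemma}

\begin{proof}
The constant cancels on the right, so we may take it to be zero. Put $\varphi=\omega_\infty(u\cdot u^*)$. Theorem \ref{th:main}(2) and (S4) give
\[
-2\log g=S_1^+(\varphi)+S_1^-(\varphi)+4\pi\big(\varphi(V_0)-E_0\big).
\]
By (S3) we have $S_1^\pm(\varphi)\ge\varphi(h^\pm)-\log\chi^{h^\pm}(1)$, and the expectations in $\varphi$ cancel. On vector states $\CE_\Rset$ is at most the expectation of $P_0$. Hence $E_0\le\inf\spec(P_0+V)=\inf\spec(P_0+V_0)$.
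\end{proof}

We choose $u$ so that $V_0$ is close to a coupling of the spin to a current. Translating or dilating $f$ only rescales the argument of $Z$, so it does not change $g$. We may thus assume $\int xf(x)\,dx=0$ and replace $f$ by
\[
f_\eps=\eps^{-1}f(\cdot/\eps),\qquad\eps=\lambda^{0.27}.
\]
Write $b_\eps=b(f_\eps)$. For a real function $v$ put $B(v)=\int v(x)\alpha_x(b_\eps)\,dx$. These operators have norm $O(1/\eps)$.

The vector $B(v)\Omega$ describes a particle and a hole with energies $p,q>0$. Its wave function is a constant multiple of $\hat v(p+q)\hat f(\eps p)\hat f(\eps q)$, where $\hat v(p)=\int v(x)e^{ipx}dx$. For $v\in C_c^\infty$ let $\zeta(v)$ be the vector obtained by omitting the two factors $\hat f$. Since $\hat f(p)=1+O(p^2)$, we find, with a constant $C_0>0$,
\begin{equation}\label{eq:zeta}
\begin{gathered}
\|B(v)\Omega-\zeta(v)\|=O(\eps^2),\qquad P_0\zeta(v)=i\zeta(v'),\\
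\im\la\zeta(v_1),\zeta(v_2)\ra=C_0\int v_1v_2'\,dx .
\end{gathered}
\end{equation}
Under the affine group $\zeta(v)$ transforms as the scalar function $v$.

Fix a probability density $m\in C_c^\infty(-\frac12,\frac12)$ with distribution function $M$. Put $A=B(1_{(0,\infty)}-M)$ and $u=e^{i\lambda A}$. Then $\delta(A)=B(m)-b_\eps$. We fix the constant in Lemma \ref{lem:bound} by $\chi(V_0)=0$.

\begin{Lemma}\label{lem:Y}
We have $V_0=\lambda B(m)+Y$ with $\|Y\|=O(\lambda^{1.46})$ and $\|Y\Omega\|=O(\lambda^{1.7})$.
\end{Lemma}

\begin{proof}
Expand $u$. Before subtraction of its mean, $Y$ is $\lambda^2$ times a linear combination of $[A,b_\eps]$ and $[A,B(m)]$, up to an error of norm $O((\lambda/\eps)^3)$. This gives the first bound.

Let $y=\sum s^ay^a$ be $b_\eps$ or $B(m)$, and write $A=\sum s^aA^a$. The wave function shows that $\|A^a\Omega\|^2=O(|\log\eps|)$. Translates of the $j^a(f_\eps)$ commute unless their distance is $O(\eps)$, so $\|[A^a,y^{a'}]\|=O(1/\eps)$. Moving the $A^a$ to the right we obtain $\|[A,y]\Omega\|=O(\eps^{-1}|\log\eps|^{1/2})$. This gives the second bound.
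\end{proof}

We shall apply Lemma \ref{lem:bound} with
\[
h^\pm=\lambda y^\pm-2\pi Y,\qquad y^\pm=-2\pi B\big((1\pm x)m\big).
\]
Araki's expansion \cite[Section 5.4.1]{BR97} reads $\frac12\chi^{h^\pm}(1)=1+\sum_{n\ge2}Z_n^\pm(h^\pm)$, where
\[
Z_n^\pm(h)=\int_{0\le t_1\le\dots\le t_n\le1}\la\Omega,h\,e^{-(t_2-t_1)K^\pm}h\cdots e^{-(t_n-t_{n-1})K^\pm}h\,\Omega\ra\,d^nt .
\]

We begin with the second order. Let $\CK$ be the closure of the real space of vectors $y\Omega$ with self-adjoint $y\in\CB(-\frac34,\frac34)$. For small $\lambda$ it contains $V_0\Omega$, $h^\pm\Omega$ and $\eta^\pm:=-2\pi\zeta((1\pm x)m)$. For $\xi\in\CK$ put
\[
\ell(\xi)=-2\im\la\xi,\zeta(v)\ra,
\]
where $v\in C_c^\infty$ equals $M$ near $[-\frac34,\frac34]$. The choice of $v$ does not matter. Indeed, $\chi$ is tracial on $\CA$, so $\chi([y,s^aj])=0$ for every even field operator $j$ localized away from $y$.

Let $m_s^\pm$ be the image of the density $m$ under the dilation implemented by $e^{isK^\pm}$. Let $v_s^\pm$ be the compactly supported primitive of $m-m_s^\pm$. For large $s$ it is an admissible choice of $v$.

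\begin{Lemma}\label{lem:second}
We have
\[
Z_2^+(h^+)+Z_2^-(h^-)=-4\pi\Big(\lambda\,\ell(V_0\Omega)-\frac{\lambda^2}2\ell(\zeta(m))\Big)+o(\lambda^3).
\]
\end{Lemma}

\begin{proof}
Fix a sign and omit it. Consider the form $(\xi,\eta)=\la\xi,K^{-1}(1-e^{-K})\eta\ra$ on the closure of the vectors $y\Omega$ with self-adjoint $y\in\CB(I_1^\pm)$. By the KMS condition it is real, symmetric and bounded by the norm. The KMS condition also gives
\[
Z_2(h)=\tfrac12(h\Omega,h\Omega),\qquad(\xi,iK\xi')=-2\im\la\xi,\xi'\ra .
\]
By (F1) we have $iK\zeta(v_s)=-2\pi\zeta((1\pm x)v_s')=\eta-e^{isK}\eta$. The last term tends weakly to zero as $s\to\infty$. Hence $(\xi,\eta)=\ell(\xi)$ for all $\xi\in\CK$.

By \eqref{eq:zeta} and Lemma \ref{lem:Y}, $h\Omega=\lambda\eta+O(\lambda^{1.54})$. Therefore
\[
Z_2(h)=\lambda\,\ell(h\Omega)-\tfrac12\lambda^2\ell(\eta)+O(\lambda^{3.08}).
\]
Summing over the two signs proves the claim.
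\end{proof}

Let $v_\lambda$ be the function $v_s^+$ with $e^{2\pi s}=\lambda^{-2}$, and put
\[
\rho(x_1,x_2)=m(x_1)m(x_2)\frac{M(x_1)-M(x_2)}{x_1-x_2}.
\]

\begin{Lemma}\label{lem:third}
As $\lambda\to0$,
\begin{align*}
Z_3^\pm(y^\pm)&\to\frac{3k}{16\pi}\iint\rho(x_1,x_2)\min(1\pm x_1,1\pm x_2)\,dx_1dx_2,\\
\la\zeta(v_\lambda),B(m)\zeta(v_\lambda)\ra&\to-\frac{3k}{32\pi^2}\iint\rho(x_1,x_2)\,dx_1dx_2 .
\end{align*}
\end{Lemma}

\begin{proof}
Let $G_{ij}$ be the two-point function of the field. For real test functions it is the same for particles and holes. By Wick's rule the three-point function of $j^a,j^b,j^c$ is $\frac{ik}2\epsilon^{abc}G_{12}G_{23}G_{13}$. The normalized trace of $s^as^bs^c$ is $\frac i8\epsilon^{abc}$. So the three-point function of translates of $b_\eps$ is $-\frac{3k}8G_{12}G_{23}G_{13}$.

For the imaginary modular times of $K^+$ put $\theta_j=2\pi t_j$, $X_j=1+x_j$ and $z_j=X_je^{i\theta_j}$. By (F1), $G_{12}$ is the kernel
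\[
\frac{e^{i(\theta_1+\theta_2)/2}}{2\pi i\,z_{12}},\qquad z_{12}=z_1-z_2,
\]
smeared with $f_\eps$ in both variables. It is bounded by $C/|z_{12}|$ uniformly in $\eps$. For $|z_{12}|\le C\eps$ this follows from $\|f_\eps\|^2=O(1/\eps)$, and otherwise it follows from the kernel. The product of the three bounds is integrable. By dominated convergence and antisymmetry, $Z_3^+(y^+)$ tends to
\[
\frac{3k}{8}\cdot\frac1{6(2\pi i)^3}\int d^3x\;m(x_1)m(x_2)m(x_3)\int_{[0,2\pi]^3}d^3\theta\;\sgn(\theta)\frac{z_1z_2z_3}{z_{12}z_{23}z_{13}} .
\]
Here $\sgn(\theta)$ is the sign of the permutation which orders the angles.

Let $\varsigma$ be the $2\pi$-periodic function equal to $1-\theta/\pi$ on $(0,2\pi)$. Then
\[
\sgn(\theta)=\varsigma(\theta_2-\theta_1)+\varsigma(\theta_3-\theta_2)+\varsigma(\theta_1-\theta_3),
\]
and the three terms contribute equally. Consider the first. By the residue theorem the integral over $\theta_3$ vanishes unless $x_3$ lies between $x_1$ and $x_2$, and
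\[
\iint m(x_3)\frac{z_3}{z_{23}z_{13}}\,d\theta_3\,dx_3=\frac{2\pi\,(M(x_2)-M(x_1))}{z_{12}} .
\]
Expansion in a geometric series gives
\[
\iint\varsigma(\theta_2-\theta_1)\frac{z_1z_2}{z_{12}^2}\,d\theta_1d\theta_2=\frac{4\pi}i\,\frac{\min(X_1,X_2)}{x_2-x_1}.
\]
This proves the first formula for the sign $+$. For the sign $-$ the kernel is the complex conjugate, with $X_j=1-x_j$.

For the second formula use $\zeta(v_\lambda)=i\int_0^\infty e^{-tP_0}\zeta(v_\lambda')\,dt$. The left hand side becomes
\[
-\frac{3k}8\int d^3x\;v_\lambda'(x_1)m(x_2)v_\lambda'(x_3)\int_{0=t_1<t_2<t_3}G_{12}G_{23}G_{13}\,dt_2dt_3 .
\]
Now $G_{ij}=(2\pi iz_{ij})^{-1}$ with $z_j=x_j+it_j$, smeared in $x_2$ only. Again $|G_{ij}|\le C/|z_{ij}|$. Since $|z_{13}|\ge\sqrt{t_2(t_3-t_2)}$, the time integral is bounded by $C|x_1-x_2|^{-1/2}|x_2-x_3|^{-1/2}$. In the limit we may therefore remove the smearing and replace $v_\lambda'$ by $m$.

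We repeat the previous computation with vertical lines instead of circles, and with the sign function instead of $\varsigma$. The two integrals are now
\[
\iint\frac{m(x_3)\,dt_3\,dx_3}{z_{23}z_{13}}=\frac{2\pi\,(M(x_2)-M(x_1))}{z_{12}},\qquad
\int\frac{\sgn(t_2)\,dt_2}{z_{12}^2}=\frac2{i(x_2-x_1)} .
\]
With the prefactor $-\frac{3k}8\cdot\frac1{2(2\pi i)^3}$ this gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kondo}]
We first dispose of the remaining terms in Araki's expansion. Since $\|h^\pm\|=O(\lambda^{0.73})$, the terms with $n\ge5$ add up to $O(\lambda^{3.65})$.

For $n=3,4$ we use H\"older's inequality in the non-commutative $L^p$-spaces. Let $D$ be the density of $\chi/2$. The integrands have the form $\operatorname{tr}(y_1D^{r_1}\cdots y_nD^{r_n})$ with $\sum r_j=1$, so some $r_j$ is at least $\frac14$. For self-adjoint $y$,
\[
\|yD^{1/4}\|_4^2=\|e^{-K/4}y^2\Omega\|\le\|y^2\Omega\|\le\|y\|\,\|y\Omega\| .
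\]
Thus one factor $\|y_j\|$ in the trivial bound can be replaced by $(\|y_j\|\,\|y_j\Omega\|)^{1/2}$. For $y_j=\lambda y^\pm$ and for $y_j=Y$ this improves our norm estimates by at least $\lambda^{0.12}$. Hence $Z_4^\pm(h^\pm)$ and $Z_3^\pm(h^\pm)-\lambda^3Z_3^\pm(y^\pm)$ are $O(\lambda^{2.92+0.12})=o(\lambda^3)$.

To estimate the energy we use the trial vector $\Omega+i\lambda\zeta(v_\lambda)$. We have $\|\zeta(v_\lambda)\|^2=O(|\log\lambda|)$. By \eqref{eq:zeta},
\[
\la\zeta(v_\lambda),P_0\zeta(v_\lambda)\ra=C_0\int(v_\lambda')^2dx=-\tfrac12\ell(\zeta(m))+O(\lambda^2).
\]
The term $\lambda^2\la\zeta(v_\lambda),Y\zeta(v_\lambda)\ra$ and the effect of normalizing the vector are $o(\lambda^3)$. So
\[
\inf\spec(P_0+V_0)\le\lambda\,\ell(V_0\Omega)-\frac{\lambda^2}2\ell(\zeta(m))+\lambda^3\la\zeta(v_\lambda),B(m)\zeta(v_\lambda)\ra+o(\lambda^3).
\]

Insert these estimates into Lemma \ref{lem:bound} and use $\log(1+x)\le x$. By Lemma \ref{lem:second} the terms containing $\ell$ cancel. The two minima in Lemma \ref{lem:third} add up to $2-|x_1-x_2|$, and the summand $2$ cancels against the energy. We are left with
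\[
2\log g\le2\log2-\frac{3k\lambda^3}{16\pi}\iint m(x_1)m(x_2)\,|M(x_1)-M(x_2)|\,dx_1dx_2+o(\lambda^3).
\]
The integral equals $\frac13$. This proves \eqref{eq:kondo}.

So $g<2$ for small $\lambda>0$. Corollary \ref{cor:third} gives (1) and the uniqueness in (2). Simultaneous rotations of all spins preserve $V$, $\alpha$ and $\chi$. They therefore fix the only element of $\CG$, in which $s^3$ has expectation zero. Now (3) follows from Corollary \ref{cor:stable}.
\end{proof}

\begin{thebibliography}{GHK17}
\bibitem[AD84]{AD84} N. Andrei, C. Destri, Solution of the multichannel Kondo problem, Phys. Rev. Lett. 52 (1984).
\bibitem[AL91]{AL91} I. Affleck, A. W. W. Ludwig, Universal noninteger ``ground-state degeneracy'' in critical quantum systems, Phys. Rev. Lett. 67 (1991).
\bibitem[AL93]{AL93} I. Affleck, A. W. W. Ludwig, Exact conformal-field-theory results on the multichannel Kondo effect, Phys. Rev. B 48 (1993).
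\bibitem[BGJ15]{BGJ15} G. Benfatto, G. Gallavotti, I. Jauslin, Kondo effect in a fermionic hierarchical model, J. Stat. Phys. 161 (2015).
\bibitem[BJL02]{BJL02} H. Baumg\"artel, M. Jurke, F. Lled\'o, Twisted duality of the CAR-algebra, J. Math. Phys. 43 (2002).
\bibitem[BM83]{BM83} D. D. Botvich, V. A. Malyshev, Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas, Comm. Math. Phys. 91 (1983).
\bibitem[Bo92]{Bo92} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, Comm. Math. Phys. 143 (1992).
\bibitem[BR97]{BR97} O. Bratteli, D. W. Robinson, Operator Algebras and Quantum Statistical Mechanics 2, 2nd ed., Springer, 1997.
\bibitem[CF20]{CF20} F. Ceyhan, T. Faulkner, Recovering the QNEC from the ANEC, Comm. Math. Phys. 377 (2020).
\bibitem[CST16]{CST16} H. Casini, I. Salazar Landea, G. Torroba, The $g$-theorem and quantum information theory, J. High Energy Phys. 10 (2016).
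\bibitem[EK92]{EK92} V. J. Emery, S. Kivelson, Mapping of the two-channel Kondo problem to a resonant-level model, Phys. Rev. B 46 (1992).
\bibitem[FK04]{FK04} D. Friedan, A. Konechny, Boundary entropy of one-dimensional quantum systems at low temperature, Phys. Rev. Lett. 93 (2004).
\bibitem[GHK17]{GHK17} R. Gohm, F. Haag, B. K\"ummerer, Universal preparability of states and asymptotic completeness, Comm. Math. Phys. 352 (2017).
\bibitem[Hi88]{Hi88} F. Hiai, Minimizing indices of conditional expectations onto a subfactor, Publ. RIMS 24 (1988).
\bibitem[Jo83]{Jo83} V. F. R. Jones, Index for subfactors, Invent. Math. 72 (1983).
\bibitem[JP03]{JP03} V. Jak\v si\'c, C.-A. Pillet, A note on the entropy production formula, Contemp. Math. 327 (2003).
\bibitem[KM00]{KM00} B. K\"ummerer, H. Maassen, A scattering theory for Markov chains, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 3 (2000).
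\bibitem[Ko64]{Ko64} J. Kondo, Resistance minimum in dilute magnetic alloys, Prog. Theor. Phys. 32 (1964).
\bibitem[Ko86]{Ko86} H. Kosaki, Extension of Jones' theory on index to arbitrary factors, J. Funct. Anal. 66 (1986).
\bibitem[Lo89]{Lo89} R. Longo, Index of subfactors and statistics of quantum fields I, Comm. Math. Phys. 126 (1989).
\bibitem[Lo97]{Lo97} R. Longo, An analogue of the Kac--Wakimoto formula and black hole conditional entropy, Comm. Math. Phys. 186 (1997).
\bibitem[ML97]{ML97} J. M. Maldacena, A. W. W. Ludwig, Majorana fermions, exact mapping between quantum impurity fixed points with four bulk fermion species, and solution of the ``unitarity puzzle'', Nucl. Phys. B 506 (1997).
\bibitem[OP93]{OP93} M. Ohya, D. Petz, Quantum Entropy and Its Use, Springer, 1993.
\bibitem[PW78]{PW78} W. Pusz, S. L. Woronowicz, Passive states and KMS states for general quantum systems, Comm. Math. Phys. 58 (1978).
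\bibitem[Ro73]{Ro73} D. W. Robinson, Return to equilibrium, Comm. Math. Phys. 31 (1973).
\bibitem[Ta03]{Ta03} M. Takesaki, Theory of Operator Algebras II, Springer, 2003.
\bibitem[TW84]{TW84} A. M. Tsvelick, P. B. Wiegmann, Solution of the $n$-channel Kondo problem (scaling and integrability), Z. Phys. B 54 (1984).
\bibitem[Wa98]{Wa98} A. Wassermann, Operator algebras and conformal field theory III, Invent. Math. 133 (1998).
\bibitem[Wi75]{Wi75} K. G. Wilson, The renormalization group: critical phenomena and the Kondo problem, Rev. Mod. Phys. 47 (1975).
\end{thebibliography}

\end{document}
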